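# A stretched exponential for pushed self-avoiding walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A self-avoiding walk in a half-space is *pushed* when it receives the weight $y^{-h}$, where $h$ is its maximal height and $y>1$. We prove that on $\mathbb Z^d$, for every $d\ge2$, the weighted number $Z_n(y)$ of such walks with $n$ steps satisfies
$$\mu^n e^{-Cn^{2/3}}\le Z_n(y)\le \mu^n e^{-\kappa n^{\sigma}},$$
where $\mu$ is the connective constant and $\sigma>0$. This establishes the stretched exponential predicted by Beaton, Guttmann, Jensen and Lawler, though not its exponent. The main step is to show that confinement to a slab of thickness $T$ lowers the connective constant by at least an inverse power of $T$. The method also lowers the exponent $1/2$ in the Hammersley–Welsh bound on the square lattice for all lengths: there are at most $\mu^n\exp(Cn^{20/41}\log n)$ self-avoiding walks with $n$ steps.

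## 1 Introduction

Self-avoiding walks are the standard lattice model of a polymer. Let $c_n$ be the number of $n$-step self-avoiding walks on $\mathbb Z^d$, up to translation, and let $\mu=\lim c_n^{1/n}$. We call the last coordinate the *height*. The *span* $\operatorname{sp}(\omega)$ of a walk is the difference between its greatest and least heights. A *half-space walk* stays strictly above its starting height, and it is a *bridge* if it also ends at its greatest height.

To model a polymer pressed against a wall, fix $y>1$. Let $Z_n(y)$ be the sum of $y^{-\operatorname{sp}(\omega)}$ over all $n$-step half-space walks, and let $Z_n^{\rm b}(y)$ be the same sum over bridges. We show that both sequences contain a stretched exponential.

**Theorem 1.1.** *For every $d\ge2$ there is $\sigma>0$ with the following property. For every $y>1$ there are $C,\kappa>0$ such that, for all large $n$,*
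$$\mu^n e^{-Cn^{2/3}}\le Z_n^{\rm b}(y)\le Z_n(y)\le \mu^n e^{-\kappa n^{\sigma}}.$$

For $d=2$, Beaton, Guttmann, Jensen and Lawler [2] predicted the exponent $3/7$, using the conjectured scaling limit of the walk and series analysis. We do not prove this value: our $\sigma$ is small and has not been optimized. We do prove that $3/7$ follows from the predicted behavior of the connective constants of strips (Theorem 5.5). To our knowledge, even the superpolynomial decay of $Z_n(y)/\mu^n$ was open on the square lattice.

Proofs of stretched exponentials usually rest on an exact description of the model. This is so for pushed Dyck paths [10] and for the lamplighter group [17]. It is also so for compacted binary trees, where Elvey Price, Fang and Wallner [7] bound the solution of a two-parameter recurrence by Airy functions. They list pushed self-avoiding walks among the cases with only a non-rigorous argument. Here no usable recurrence is available and $\mu$ is unknown. We therefore compare families of walks with one another, in such a way that the value of $\mu$ is never needed.

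The central estimate concerns slabs. Let $c_{n,T}$ count the $n$-step self-avoiding walks of span at most $T$. This sequence is submultiplicative in $n$, so we may set
$$\mu_T=\lim_{n\to\infty}c_{n,T}^{1/n}=\inf_n c_{n,T}^{1/n},\qquad \delta_T=\log(\mu/\mu_T).$$
Hammersley and Whittington [12] showed that $\delta_T$ is positive and tends to $0$; see also [16, Section 8.2]. Daoud and de Gennes [3] predicted that it decays like a power of $T$. We are not aware of an earlier polynomial lower bound on $\mathbb Z^2$ or $\mathbb Z^3$.

**Theorem 1.2.** *For every $d\ge2$ there is an integer $K$ such that*
$$c_{n,T}\le\mu^n\exp(-nT^{-K})\qquad\text{for all } T\ge2 \text{ and } n\ge T^K.$$
*In particular, $\delta_T\ge T^{-K}$.*

The proof is a dichotomy about *arches*, which are walks lying below the chord that joins their endpoints. If long arches are rare, then so are walks in a slab, because every such walk contains many long arches or long bridges. If long arches are common, then so are large polygons, and attaching these to a walk in the slab produces many walks that leave it.

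To treat every $y>1$ we also need to know that the half-space walks of span at most $T$ have total critical weight $e^{o(T)}$. We prove a polynomial improvement of this by examining three consecutive branches in the decomposition of Hammersley and Welsh [11].

That argument has an application to unweighted walks. The bound $c_n\le\mu^ne^{C\sqrt n}$ dates from 1962 [11]. Kesten [15] lowered the exponent for $d\ge3$. On $\mathbb Z^2$, Hutchcroft [13] replaced $C\sqrt n$ by $o(\sqrt n)$, and Duminil-Copin, Ganguly, Hammond and Manolescu [4] reached $n^{1/2-\varepsilon}$ along a set of $n$ of upper density one. We obtain $Cn^{20/41}\log n$ for every $n\ge2$ (Theorem 6.1).

Several ingredients are borrowed. Closing two walks into a polygon is classical [16, Section 3.2]. Polygon insertion is used in [6] and [4]. Zigzags are studied through Kesten's measure on bridges by Duminil-Copin and Hammond [5]. The new steps are the decomposition in Lemma 4.1, the resulting dichotomy, and the three-branch estimate in Lemma 5.2.

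**Plan of the article.** Section 2 collects facts about bridges and introduces arches. Section 3 explains heuristically where the stretched exponential comes from. We prove Theorem 1.2 in Section 4, and Theorem 1.1 and its consequences in Section 5. Section 6 contains the new bound on $c_n$.

## 2 Bridges, arches and polygons

All walks are self-avoiding and are counted up to translation. A walk $\omega$ with $|\omega|$ steps has *weight* $\mu^{-|\omega|}$, and the weight of a family is the sum of the weights of its members. We write $x$ and $h$ for the first and last coordinates, $x_t$ and $h_t$ for their values at time $t$, and $\omega[s,t]$ for a subwalk. The unit vectors are $e_1,\dots,e_d$. Positive constants $C,\kappa$ may change from line to line. They depend only on $d$, and on $y$ where it occurs.

### 2.1 Bridges

Let $b_n$ count $n$-step bridges, and let $q_n$ count $n$-step self-avoiding polygons up to translation. We use the classical bounds [16, Sections 1.2, 3.1 and 3.2]
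$$\mu^n\le c_n\le e^{C\sqrt n}\mu^n,\qquad e^{-C\sqrt n}\mu^n\le b_n\le\mu^n,\qquad q_n\le(d-1)\mu^n. \tag{1}$$

A concatenation of bridges is a bridge. Every bridge is uniquely a concatenation of irreducible ones, which we call its *factors*. Kesten's relation states that the irreducible bridges have total weight $1$; see [14] and [16, Section 4.2].

Their weights thus define a random irreducible bridge $\gamma$. If $\gamma_1,\gamma_2,\dots$ are independent copies, the weight of a family of bridges is the expected number of $k\ge0$ for which $\gamma_1\cdots\gamma_k$ lies in the family. In particular, **the bridges with a given span, a given length, or a given number of factors have weight at most $1$.**

**Lemma 2.1.** *Let $\xi$ be either the length or the span, and let $U_\xi(s)$ be the weight of the bridges with $\xi\le s$. For integers $1\le s\le T$,*
$$\mathbb P(\xi(\gamma)>s)\le\frac{2T}{s\,U_\xi(T)}.$$

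*Proof.* The number $U_\xi(s)$ is the expected number of partial sums of the $\xi(\gamma_i)$ in $[0,s]$. At most one of these is followed by an increment larger than $s$. Hence $U_\xi(s)\,\mathbb P(\xi(\gamma)>s)\le1$.

By the Markov property, any $s+1$ consecutive integers contain on average at most $U_\xi(s)$ partial sums. Covering $[0,T]$ by such intervals gives $U_\xi(T)\le(2T/s)U_\xi(s)$. ∎

We recall the decomposition of [11]. Cut a half-space walk at the last time of its maximal height. Cut the remainder at the last time of its minimal height, and continue alternately. After reflecting every second piece, we obtain bridges with strictly decreasing spans, called the *branches*. The set of branches determines the walk.

Let $F_n$ be the weight of the half-space walks with at most $n$ steps. Let $H_T$ be the weight of those of span at most $T$. The decomposition gives
$$F_n\le\exp\Big(\sum_{m=1}^nb_m\mu^{-m}\Big),\qquad H_T\le\exp\big(U_{\rm sp}(T)\big). \tag{2}$$
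Now cut an arbitrary walk at its last lowest vertex, reverse the first part, and prefix that part with an upward step. This yields two half-space walks, so
$$\sum_{m\le n}c_m\mu^{-m}\le\mu F_{n+1}^2. \tag{3}$$

An *$x$-bridge* is a bridge with respect to $x$ instead of $h$. A *crossing* is a walk on which $x$ is minimal at one endpoint and maximal at the other. Its *width* is the difference of these two values. A crossing becomes an $x$-bridge if we reflect it when necessary and prefix a step $e_1$.

### 2.2 Arches

**Definition 2.2.** The *slope* of a walk with displacement $v$ is $\lambda=h(v)/x(v)$ if $x(v)\ne0$, and $\lambda=0$ otherwise. The walk is an *arch* if $h-\lambda x$ attains its maximum along the walk at both endpoints. An arch of slope $0$ is *flat*.

Let $\alpha_m$ be the weight of the $m$-step arches, with $\alpha_0=1$.

**Lemma 2.3.** *For $m\ge1$,*
$$b_m\mu^{-m}\le m\alpha_m\qquad\text{and}\qquad \alpha_m^2\le Cm^{d+1}q_{2m+2}\,\mu^{-2m-2}.$$
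*In particular, $\alpha_m\le Cm^d$.*

*Proof.* Let $\omega$ be an $m$-step $x$-bridge of slope $\lambda$, and let $t\in[0,m-1]$ maximize $h-\lambda x$. The concatenation of two copies of $\omega$ is self-avoiding, and its subwalk from time $t$ to time $t+m$ is an arch. This arch and $t$ determine $\omega$, which proves the first inequality.

Next, let $\omega,\omega'$ be $m$-step arches from $0$ to the same point $v$. They have the same slope $\lambda$. The function $h-\lambda x$ is at most $0$ on $\omega$. It is at least $1$ on the walk $v+e_d-\omega'$, which runs from $v+e_d$ to $e_d$. Two vertical steps therefore join these walks into a rooted oriented polygon, which determines the pair.

There are $(4m+4)q_{2m+2}$ such polygons and at most $(2m+1)^d$ points $v$. The Cauchy–Schwarz inequality gives the second inequality, and (1) gives the last claim. ∎

## 3 Heuristic analysis

Nothing in this section is used in the proofs.

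Keeping a walk below height $T$ should cost a factor $e^{-n\delta_T}$, while reaching height $T$ costs a factor $y^{-T}$. This suggests
$$-\log\frac{Z_n(y)}{\mu^n}\approx\min_T\,(T\log y+n\delta_T).$$
If a free walk needs about $T^{1/\nu}$ steps to travel a distance $T$, one expects $\delta_T\approx T^{-1/\nu}$. The minimum is then of order $n^{\nu/(1+\nu)}$. The value $\nu=1/2$ gives the exponent $1/3$ of pushed Dyck paths, and the conjectured planar value $\nu=3/4$ gives $3/7$.

Two things could spoil this picture. If $\delta_T$ were exponentially small in $T$, the minimum would be only logarithmic in $n$. Also, (2) by itself allows $H_T$ to grow exponentially, which could cancel the factor $y^{-T}$. We exclude these possibilities in Sections 4 and 5.2.

## 4 Proof of the polynomial gap for slabs

Let $T$ be large, and put
$$W=(T+1)^d,\qquad L=2(T+1)W,\qquad D=3(T+1)LW^2,\qquad N=(T+1)D^{d-1}.$$
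All four are polynomials in $T$, and $N\ge W^3$. An arch is *long* if it has at least $W$ steps, and *short* otherwise. We distinguish two cases according to the size of
$$A=\sum_{m=W}^{N+1}\alpha_m .$$

### 4.1 Few arches

A *block* is a walk with at most $N$ steps that is of one of two kinds:

1. a crossing with at least $W$ steps;
2. a concatenation of arches, at least one of them long and at most three of them short.

**Lemma 4.1.** *Every $N$-step walk of span at most $T$ contains $W$ consecutive blocks, possibly after exchanging $x$ with another of the first $d-1$ coordinates.*

*Proof.* The walk has more than $(T+1)D^{d-1}$ vertices. Hence one of the first $d-1$ coordinates, say $x$, has range at least $D$, and the walk contains a crossing of width at least $D$.

*Step 1: removing large backtracks.* Cut this crossing into as many crossings of width at least $W$ as possible. If there are at least $W$ pieces, we are done. Otherwise some piece has width at least $D/W$, and by symmetry we may assume that it runs to the right. We claim that on this piece
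$$x_t\ge x_s-W\qquad\text{whenever } s\le t. \tag{4}$$
If not, choose $s<t$ maximizing $x_s-x_t$. Then $x_s$ is the maximum of $x$ up to time $t$, and $x_t$ is the minimum of $x$ from time $s$ on. Cutting at $s$ and $t$ gives three crossings, each of width at least $x_s-x_t>W$. This contradicts the maximality of the number of pieces. From now on, all times belong to this piece.

*Step 2: anchors.* Call a time $a$ an *anchor* if $h_t\le h_a$ whenever $|x_t-x_a|\le L$. From a time that is not an anchor we can move to a higher vertex while changing $x$ by at most $L$. After at most $T$ such moves we reach an anchor.

Since $D/W=3(T+1)LW$, we may start this procedure from $W+1$ vertices whose $x$-coordinates are spaced by $3(T+1)L$. We obtain $W+1$ anchors whose $x$-coordinates increase by more than $L$ each time. By (4), they are visited in this order. It remains to show that $\omega[a,b]$ is a block when $a<b$ are two consecutive ones.

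*Step 3: the two ends.* Put $\varepsilon=1/(2W)$. For $s\in[a,b]$ we claim:

- (i) if $h_s-\varepsilon x_s\ge h_a-\varepsilon x_a$, then $\omega[a,s]$ is a flat arch;
- (ii) if $h_s+\varepsilon x_s\ge h_b+\varepsilon x_b$, then $\omega[s,b]$ is a flat arch.

In case (i) we have $x_s-x_a\le T/\varepsilon\le L-W$. By (4), every $t\in[a,s]$ then satisfies $|x_t-x_a|\le L$, and so $h_t\le h_a$. Moreover $h_a-h_s\le\varepsilon(x_a-x_s)\le1/2$, which forces $h_s=h_a$. Statement (ii) follows by reversing both time and $x$.

*Step 4: following the upper hull.* Let $\lambda_0=\varepsilon$, and let $s_0$ maximize $h-\lambda_0x$ on $[a,b]$. By (i), $\omega[a,s_0]$ is a flat arch.

Suppose that $s_i$ maximizes $h-\lambda_ix$ on $[s_i,b]$, where $-\varepsilon<\lambda_i\le\varepsilon$. If $s_i$ satisfies the hypothesis of (ii), we stop. Otherwise
$$-\varepsilon(x_b-x_{s_i})<h_b-h_{s_i}\le\lambda_i(x_b-x_{s_i}),$$
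so $x_b>x_{s_i}$. Define
$$\lambda_{i+1}=\max\Big\{\frac{h_t-h_{s_i}}{x_t-x_{s_i}}:\ t\in[s_i,b],\ x_t>x_{s_i}\Big\}\in(-\varepsilon,\lambda_i],$$
and let $s_{i+1}$ attain this maximum with $x_{s_{i+1}}$ as large as possible.

Both $s_i$ and $s_{i+1}$ maximize $h-\lambda_{i+1}x$ on $[s_i,b]$. For times with $x_t>x_{s_i}$ this holds by definition, and for the others it follows from $\lambda_{i+1}\le\lambda_i$. Thus $\omega[s_i,s_{i+1}]$ is an arch of slope $\lambda_{i+1}$. The times $s_i$ increase strictly, so the process stops.

By the choice of the $s_i$ we have $\lambda_1>\lambda_2>\cdots$. Hence at most three of our arches are flat, counting the two ends. An arch whose slope satisfies $0<|\lambda|\le\varepsilon$ changes $x$ by at least $2W$, so it is long. Finally, $x_b-x_a>L>3W$, so three short arches cannot make up $\omega[a,b]$. ∎

**Lemma 4.2.** *If $A\le N^{-d-2}$ and $T$ is large, then $c_{N,T}\le e^{-1}\mu^N$.*

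*Proof.* By Lemma 2.3, blocks of the first kind have weight at most $2\mu(N+1)A\le C/N$. The short arches, including the empty one, have weight $A_0\le CW^{d+1}$, so $A_0^3\le CN^{d+1}$. Blocks of the second kind therefore have weight at most
$$\sum_{r\ge1}\binom{r+3}{3}A_0^3A^r\le5A_0^3A\le C/N.$$

Lemma 2.3 and (1) also give
$$\sum_{m=1}^{N+1}b_m\mu^{-m}\le W-1+(N+1)A\le W.$$
By (2) and (3), all walks with at most $N$ steps have total weight at most $\mu e^{2W}$. We apply this bound to the parts before and after the blocks of Lemma 4.1, and obtain
$$c_{N,T}\,\mu^{-N}\le(d-1)\,\mu^2e^{4W}(C/N)^W.$$
The right-hand side tends to $0$ as $T\to\infty$. ∎

### 4.2 Many arches

**Lemma 4.3.** *If $A>N^{-d-2}$ and $T$ is large, then for $n\ge N^C$,*
$$c_{n,T}\le\mu^n\exp\big(C\sqrt n-nN^{-C}\big).$$

*Proof.* Some $m\in[W,N+1]$ has $\alpha_m\ge N^{-d-3}$. Put $p=2m+2$. Lemma 2.3 gives $q_p\mu^{-p}\ge N^{-C}$.

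*Tall polygons.* Since $p>(T+1)^d$, every $p$-step polygon has range greater than $T$ in some coordinate. Every polygon also has an edge in its lowest level. By symmetry, for each $i<d$ we can choose $P=\lceil q_p/d^2\rceil$ polygons that have span greater than $T$ and a lowest-level edge parallel to $e_i$. We mark one such edge in each.

*Sites.* Let $\omega$ be an $n$-step walk of span at most $T$, placed with least height $0$. Measure horizontal distance by the maximum norm of the first $d-1$ coordinates. A *summit* is a vertex of $\omega$ with no higher vertex of $\omega$ within horizontal distance $p$. As in Step 2 above, every vertex is within horizontal distance $Tp$ of a summit.

Fix a maximal set of summits at mutual horizontal distance greater than $2p$. Every vertex is within horizontal distance $(T+2)p$ of this set, so the set has at least
$$\frac{n+1}{(T+1)\,(2(T+2)p+1)^{d-1}}$$
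elements. Discard the endpoints of $\omega$ and call the remaining elements *sites*. For $n\ge N^C$ there are at least $\rho n$ sites, where $\rho=N^{-C}$.

*Insertion.* The vertex just above a site is not on $\omega$. Hence $\omega$ has a horizontal edge $e$ at the site. Place one of the $P$ polygons for the direction of $e$ so that its marked edge is $e+e_d$. Replace $e$ and $e+e_d$ by the two vertical edges joining them. This inserts a detour of $p$ vertices, and the detour rises above height $T$.

The detour lies above the site and within horizontal distance $p/2$ of it. It therefore meets neither $\omega$ nor a detour at another site. Doing this at $j$ sites gives a self-avoiding walk with $n+jp$ steps.

*Counting.* The new walk still has least height $0$, and its vertices above height $T$ all lie in detours. The first such vertex locates the first detour up to $p$ choices. Removing that detour and repeating, we see that the construction is at most $p^j$-to-one. Thus, for $1\le j\le\rho n$,
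$$c_{n+jp}\ge c_{n,T}\binom{\lceil\rho n\rceil}{j}\Big(\frac Pp\Big)^j\ge c_{n,T}\Big(\frac{\rho nP}{jp}\Big)^j .$$

Take $j=\lfloor\eta n\rfloor$, where $\eta=\rho P\mu^{-p}/(3p)\ge N^{-C}$. By (1) we have $P\mu^{-p}\le d-1$, so $j\le\rho n$ and $jp\le n$. The last display and (1) now give
$$c_{n,T}\le c_{n+jp}\,\mu^{-jp}\,3^{-j}\le\mu^n\exp\big(C\sqrt n-\lfloor\eta n\rfloor\big).\qquad ∎$$

*Proof of Theorem 1.2.* In the case of Lemma 4.2, submultiplicativity and (1) give
$$c_{n,T}\le\mu^n\exp\big(C\sqrt n-\lfloor n/N\rfloor\big).$$
So the conclusion of Lemma 4.3 holds in both cases. Since $N$ is a polynomial in $T$, the theorem follows for $T\ge T_0$ once $K$ is large enough. For $2\le T<T_0$ we use $c_{n,T}\le c_{n,T_0}$ and enlarge $K$. ∎

## 5 Proof of the stretched exponential for pushed walks

### 5.1 Lower bound

Let $b_{m,T}$ count the $m$-step $x$-bridges of span at most $T$.

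**Lemma 5.1.** *For $m,T\ge1$ we have $Z^{\rm b}_{m+3T+2}(y)\ge y^{-4T-1}b_{m,T}$.*

*Proof.* Take $T+1$ steps up, follow the $x$-bridge, take one step $e_1$, and take $2T$ steps up. The middle part has heights in $[1,2T+1]$, and the final height lies in $[2T+1,4T+1]$. The result is a bridge. ∎

Put $k=\lceil n^{2/3}\rceil$, $T=4k$ and $m=n-3T-2$. Concatenate $\lfloor m/k\rfloor$ $x$-bridges of length $k$, and pad with steps $e_1$ to length $m$. Choose each $x$-bridge to have height displacement at most $0$ if the current height is nonnegative, and at least $0$ otherwise.

There are at least $b_k/2$ choices each time, and all heights stay in $[-2k,2k]$. By Lemma 5.1 and (1),
$$Z_n^{\rm b}(y)\ge y^{-4T-1}(b_k/2)^{\lfloor m/k\rfloor}\ge\mu^n\exp\big(-Ck-Cn/\sqrt k\big).$$
This is the lower bound of Theorem 1.1.

### 5.2 Upper bound

The bound (2) treats the branches as independent. The next lemma shows that, when irreducible bridges are rarely long, three consecutive branches of nearly equal span are much rarer than this suggests.

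**Lemma 5.2.** *Let $g\ge2$, $\ell\ge1$ and $T$ be integers with*
$$\mathbb P(|\gamma|>\ell)\le3g^{-4}\qquad\text{and}\qquad T\ge g^{11}\ell^2.$$
*Then $\log H_T\le C(T/g)\log T$.*

*Proof.* A *tight triple* is a half-space walk with exactly three branches $\beta_1,\beta_2,\beta_3$, whose spans satisfy
$$T\ge t_1>t_2>t_3\ge t_1-g.$$
We first show that the tight triples have weight at most $CT/g$.

Let $v$ be the vertex between $\beta_1$ and $\beta_2$, and let $w$ be the final vertex. Given one of the three spans, there are at most $g^2$ choices for the other two. So, given one branch, the other two have total weight at most $g^2$. Put $r=g^8\ell^2$. We consider four classes of tight triples.

*(a) One of the last $g$ factors of $\beta_1$, or of the first $g$ factors of $\beta_2$, has more than $\ell$ steps.* Such a $\beta_1$ consists of a bridge of span at most $T$, a factor with more than $\ell$ steps, and fewer than $g$ further factors. These have weight at most $(T+1)\cdot3g^{-4}\cdot g$. The same bound holds for $\beta_2$. Hence this class has weight at most $CT/g$.

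*(b) Fewer than $r$ factors of $\beta_3$ have nonzero $x$-displacement.* The $x$-displacement of $\gamma$ is nonzero with some probability $p_0>0$. The bridges $\beta_3$ in question have total weight $r/p_0$, this being the expected waiting time for $r$ successes. The class has weight at most $rg^2/p_0\le CT/g$.

*(c) We are not in (b), and $|x(w)-x(v)|\le2g\ell$.* Fix $\beta_1,\beta_2$ and $t_3$. The $x$-displacement of $\beta_3$ is then restricted to $4g\ell+1$ values.

Reflecting any set of factors of $\beta_3$ in the coordinate $x$ preserves its span and its weight. By Erdős's form of the Littlewood–Offord lemma [8], a sum of at least $r$ nonzero numbers with independent uniform signs takes any given value with probability at most $r^{-1/2}$. So this class has weight at most
$$Tg^2(4g\ell+1)\,r^{-1/2}\le5T/g.$$

*(d) We are not in (a), and $|x(w)-x(v)|>2g\ell$.* Append a bridge $\beta_4$ made of exactly $g$ factors, each with at most $\ell$ steps. These bridges have weight at least $(1-3g^{-4})^g\ge1/2$.

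We claim that the result is self-avoiding. Apart from its first vertex, $\beta_4$ lies strictly above $w$, so it avoids $\beta_3$. The height of $w$ is $t_1-(t_2-t_3)>t_1-g$. Thus any vertex of $\beta_1$ or $\beta_2$ above $w$ lies in the last $g$ factors of $\beta_1$ or the first $g$ factors of $\beta_2$. Its $x$-coordinate is therefore within $g\ell$ of $x(v)$. The $x$-coordinates on $\beta_4$ are within $g\ell$ of $x(w)$, which proves the claim.

Since $\beta_4$ has span at least $g$, the new walk ends above $v$ and is a bridge. We count the points at which it splits into factors.

- Such a point on $\beta_1$ has height less than $t_1-t_2<g$, because the walk later descends to height $t_1-t_2$.
- There is none after $v$ on $\beta_2$ or $\beta_3$, because these vertices are lower than $v$.
- Such a point on $\beta_4$ also splits $\beta_4$.

So the new bridge has at most $2g$ factors, and all such nonempty bridges have total weight $2g$. The new bridge and the number $|\beta_4|\le g\ell$ determine the triple and $\beta_4$. Hence class (d) has weight at most $2\cdot g\ell\cdot2g\le4T/g$.

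These classes cover all tight triples, which proves the claimed bound $CT/g$.

Now group the branches of a half-space walk of span at most $T$ into consecutive triples. At most two branches are left over. Since the spans decrease, at most $T/g$ of the triples fail to be tight, and each of these ranges over a family of weight at most $T^3$. The walk is determined by its set of triples and the leftover branches. Therefore
$$H_T\le(T+1)^2\,(T^3+1)^{T/g}\exp(CT/g).\qquad ∎$$

**Proposition 5.3.** *There is $\varepsilon>0$ such that $H_T\le\exp(T^{1-\varepsilon})$ for all large $T$.*

*Proof.* Take $K$ from Theorem 1.2, and put
$$g=\lfloor T^{1/(20K+11)}\rfloor,\qquad s=g^5,\qquad \ell=s^{2K}.$$
Then $T\ge g^{11}\ell^2$. If $U_{\rm sp}(T)\le T/g$, the claim follows from (2).

Otherwise Lemma 2.1 gives $\mathbb P(\operatorname{sp}(\gamma)>s)\le2g^{-4}$. By Theorem 1.2, for large $T$,
$$\mathbb P\big(\operatorname{sp}(\gamma)\le s,\ |\gamma|>\ell\big)\le\sum_{n>\ell}e^{-n/s^K}\le s^Ke^{-s^K}\le g^{-4}.$$
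So Lemma 5.2 applies, and the claim follows. ∎

To finish the proof of Theorem 1.1, put $\sigma=1/(K+1)$ and $T=\lfloor n^\sigma\rfloor$. We use Theorem 1.2 for spans up to $T$, and Proposition 5.3 for larger spans. For large $n$ this gives
$$\frac{Z_n(y)}{\mu^n}\le\exp(-nT^{-K})+\sum_{t>T}y^{-t}H_t\le e^{-T}+\sum_{t>T}y^{-t/2}\le e^{-\kappa n^\sigma}.\qquad ∎$$

### 5.3 The exponent in the plane

For $d=2$ the heuristic of Section 3 is correct up to logarithmic factors.

**Lemma 5.4.** *Let $d=2$, $n\ge2$ and $1\le T\le n$. Then*
$$\mu_T^n\le c_{n,T}\le n^{CT}\,b_{n+2T+2,\,T}\le n^{2CT}\mu_T^n .$$

*Proof.* The first inequality follows from submultiplicativity.

For the second, apply the decompositions of Section 2.1 in the direction $x$. The branches of each half have nested $x$-ranges, so they all cross one vertical line between two columns. At most $T+1$ edges of the strip cross that line. Hence the walk is a concatenation of at most $2T+2$ crossings.

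Reflect the leftward crossings, insert a step $e_1$ before each crossing, and pad with steps $e_1$ to length $n+2T+2$. The result is an $x$-bridge of span at most $T$. Together with the cutting times and the directions, it determines the original walk.

For the third, fix the initial and final heights of an $m$-step $x$-bridge in the strip $0\le h\le T$. Append a step $e_1$ and a vertical segment back to the initial height. The resulting walks have a common length, at most $m+T+1$, and can be concatenated freely within the strip. There are thus at most $\mu_T^{m+T+1}$ of them, and $b_{m,T}\le(T+1)^2\mu_T^{m+T+1}$. ∎

**Theorem 5.5.** *Let $d=2$, $y>1$ and $E_n=\min_{T\ge1}(T+n\delta_T)$. For all large $n$,*
$$\mu^n e^{-CE_n\log n}\le Z_n^{\rm b}(y)\le Z_n(y)\le\mu^ne^{-\kappa E_n/\log n}.$$
*In particular, the prediction $\delta_T=T^{-4/3+o(1)}$ implies $Z_n(y)=\mu^n\exp(-n^{3/7+o(1)})$.*

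*Proof.* Let $T$ attain the minimum. If $T>n/20$, the lower bound follows from Theorem 1.1. Otherwise Lemma 5.1 and Lemma 5.4, applied at length $n-5T-4$, give
$$Z_n^{\rm b}(y)\ge y^{-4T-1}n^{-CT}\mu_T^{\,n-5T-4}\ge\mu^ne^{-CE_n\log n}.$$

For the upper bound, note that $E_n\ge\kappa n^\sigma$ by Theorem 1.2. By Lemma 5.4, there is a constant $C_1$ such that the walks of span $t$ contribute to $Z_n(y)/\mu^n$ at most
$$y^{-t}\min\big(H_t,\ n^{C_1t}e^{-n\delta_t}\big).$$
If $n\delta_t\ge2C_1t\log n$, this is at most $y^{-t}e^{-n\delta_t/2}\le e^{-\kappa E_n}$. Otherwise $t\ge\kappa E_n/\log n$, and Proposition 5.3 bounds the contribution by $y^{-t/2}$. Summing over $t\le n$ completes the proof. ∎

### 5.4 The generating function

The following deduction is of the kind used by Garrabrant and Pak [9] for random walks on groups.

**Corollary 5.6.** *For $d\ge2$ and rational $y>1$, neither $\sum_nZ_n(y)z^n$ nor $\sum_nZ_n^{\rm b}(y)z^n$ is D-finite.*

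*Proof.* The coefficients are rational, and both their size and their common denominators grow at most exponentially. If such a series is D-finite, it is a G-function. By the theorems of André, Chudnovsky and Katz [1], it then satisfies a linear differential equation all of whose singular points are regular, with rational exponents. So it becomes unbounded, after finitely many differentiations, on the radial approach to any singularity on its circle of convergence.

By Theorem 1.1, however, the radius of convergence is $1/\mu$, and every derivative is bounded in the disc. This is a contradiction. ∎

## 6 The number of self-avoiding walks

We now apply Lemma 5.2 with length in place of span. The argument does not use Theorem 1.2. It works in every dimension, but for $d\ge3$ the bound of Kesten [15] is stronger.

**Theorem 6.1.** *On $\mathbb Z^2$ there is a constant $C$ such that, for every $n\ge2$,*
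$$c_n\le\mu^n\exp\big(Cn^{20/41}\log n\big).$$

*Proof.* Put $g=\lceil n^{1/41}\rceil$ and $T=g^{21}$, so that $n/T\le T/g=g^{20}$. Let $V$ be the weight of the bridges with at most $T$ steps.

A half-space walk with at most $n$ steps has at most $n/T$ branches with more than $T$ steps. Each of them ranges over a family of weight at most $n$. Setting these branches aside gives
$$F_n\le(n+1)^{n/T}e^{V}.$$
The branches of span greater than $T$ also number at most $n/T$. They come first, and the rest of the walk is, up to reflection, a half-space walk of span at most $T$. Hence
$$F_n\le(n+1)^{n/T}H_T.$$

If $V\le T/g$, we use the first bound. Otherwise Lemma 2.1, applied to the length, gives $\mathbb P(|\gamma|>g^5)\le2g^{-4}$. Lemma 5.2 then applies with $\ell=g^5$, since $T=g^{11}\ell^2$, and we use the second bound.

In both cases $\log F_n\le Cg^{20}\log n$. The theorem follows from (3). ∎
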